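\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P^1}
\newcommand{\F}{\mathcal F}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\kk}{\mathbf k}
\newcommand{\eps}{\varepsilon}
\newcommand{\negl}{\mathrm{negl}}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Dyn}{Dyn}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ram}{ram}
\DeclareMathOperator{\ord}{ord}
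\DeclareMathOperator*{\avg}{avg}

\title{Marked cycle curves have boundedly many components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\F$ be a one-parameter algebraic family of rational maps that is neither isotrivial nor Latt\`es. We prove that the marked cycle curve $\Cyc_p(\F)$ and the dynatomic curve $\Dyn_p(\F)$ have a bounded number of components as $p\to\infty$. This is a dynamical counterpart of Igusa's open image theorem. We also show that the monodromy is alternating or symmetric on blocks of bounded size, and for families over $\overline\Q$ we compute the genus of every component up to an error linear in its degree.
\end{abstract}

\maketitle

\section{Introduction}

Let $\F=\{f_t\}_{t\in U}$ be an algebraic family of rational maps of degree $d\ge2$ over a smooth irreducible complex curve $U$. As $t$ moves, the points of a given period sweep out a finite branched cover of $U$, and so do the cycles.

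\begin{definition}
The \emph{dynatomic curve} $\Dyn_p(\F)$ and the \emph{marked cycle curve} $\Cyc_p(\F)$ are the smooth projective models of the covers of $U$ whose generic fibers are the points, respectively the cycles, of exact period $p$. We call $\F$ \emph{unstable} if it is neither isotrivial nor a family of Latt\`es maps.
\end{definition}

Davis, Mukundan, Stoll and Tiozzo \cite{DMST} decomposed $\Cyc_p(\F)$ into cells for the quadratic families $\Per_1(0)$ and $\Per_2(0)$, and conjectured that $\Cyc_p(\Per_2(0))$ is connected for $p\ne3$. Their work rests on a combinatorial model of parameter space. We study connectedness for an arbitrary family, where no such model is available.

\begin{theorem}\label{T:main}
For every unstable family $\F$ there is a constant $C$ such that, for all $p$, the curves $\Dyn_p(\F)$ and $\Cyc_p(\F)$ have at most $C$ components.
\end{theorem}

Equivalently, the dynatomic polynomials of a non-isotrivial, non-Latt\`es rational map over a complex function field have boundedly many irreducible factors. The constant cannot always be taken to be $1$. Our method does not decide when it can, so it does not settle the conjecture of \cite{DMST}.

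\subsection{Monodromy and genus}
Let $G^0_p$ be the normal subgroup of the monodromy group of $\Dyn_p(\F)$ generated by the loops around points of $U$. Theorem \ref{T:main} is contained in the next result.

\begin{theorem}\label{T:mono}
Let $\F$ be unstable. There are a constant $C$ and a finite set $\mathcal A\subset(0,1]\cap\Q$ such that, for all $p$:
\begin{enumerate}
\item[(a)] $G_p^0$ has at most $C$ orbits on the points of period $p$. Each has cardinality between $d^{\alpha p}/C$ and $Cd^{\alpha p}$ for some $\alpha\in\mathcal A$.
\item[(b)] Each orbit of $G^0_p$ on the cycles of period $p$ splits into blocks of at most $C$ cycles, which $G_p^0$ permutes through the full alternating or symmetric group.
\end{enumerate}
\end{theorem}

Let $h$ be the total mass of the bifurcation measure of $\F$, normalized as in Section \ref{S:setup}.

\begin{theorem}\label{T:genus}
Let $\F$ be unstable and defined over $\overline\Q$. Every component of $\Dyn_p(\F)$ of degree $D$ over $U$ has genus
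\[ \frac h2\,D\log_dD+O(D), \]
where the implied constant depends only on $\F$.
\end{theorem}

\subsection{Examples}
For $z^2+t$ we have $h=1/2$ and $D\sim2^p$, and we recover the classical asymptotic $p2^{p-2}$ for the genus.

For $t^2(z+1)^2/z$, the product of $t(z+1)/z$ over a cycle of period $p\geq 2$ equals $\pm1$. Lifting by $z=w^2$ to $t(w+1/w)$ shows that each sign occurs for about half of the cycles. Hence $\Cyc_p$ is disconnected for all large $p$.

For $t(z+1/z)$ and $p$ even, the condition $f^{p/2}(z)=-z$ cuts out components of total degree about $2^{p/2}$. Hence exponents $\alpha<1$ occur.

For a Latt\`es family, the points of period $p$ come from torsion points of an unbounded number of different orders, and Theorem \ref{T:main} fails.

\subsection{Outline}
Let $Z$ be a Galois orbit of $D$ points of period $p$. A discriminant estimate bounds its ramification by $D(h\log_dD+O(1))$ (Section \ref{S:upper}). We show that the ramification is also at least $D(hp-O(1))$, unless the cycle has a symmetry, in which case $p$ is replaced by a reduced period. Hence $Z$ contains a definite fraction of all points with its reduced period.

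For the lower bound, each of the $p$ points of the cycle contributes ramification $hD$ at the parameters where it passes near a critical point. We detect this by comparing $Z$ with a curve of iterated preimages (Sections \ref{S:ref} and \ref{S:lower}). Sections \ref{S:dist} and \ref{S:sym} ensure that different points of the cycle contribute different ramification points. The relative error must be $O(1/p)$. This forces us to work exponentially close to the punctures of $U$, where the maps degenerate.

\subsection{History}
For $z^2+t$, irreducibility and the monodromy group are due to Bousch \cite{Bousch}; see also \cite{LS,Morton}. The model for Theorem \ref{T:main} is Igusa's theorem \cite{Igusa}: the monodromy on the $n$-torsion of a non-isotrivial elliptic curve has bounded index in $\mathrm{SL}_2(\Z/n)$.

The closest earlier work is by Ji and Xie \cite{JX}. For every unstable family they prove that the gonality of dynatomic curves, and the ratio of genus to degree, tend to infinity. The principle that equidistribution and bifurcation together force ramification is theirs. Theorem \ref{T:genus} gives the exact growth of their ratio for periodic curves over $\overline\Q$. For Galois orbits of periodic points over number fields, see \cite{Yap,YD}.

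We borrow several techniques. Our determinants follow Baker \cite{Baker}, and our energy estimates follow Favre and Rivera-Letelier \cite{FRL}. Corollary \ref{C:two} is a crude relative of Yap's theorem \cite{Yap}, made uniform in the family. Levin's theorem is used to produce periodic curves in \cite{GNY}, and approximate symmetries appear in \cite{DAO}. Discarding the sheets that are not graphs, and counting tangencies with a holomorphic motion, come from the theory of laminar currents \cite{BLS,Duj}.

\section{Setup}\label{S:setup}

Constants $C,c>0$, and those implied by $O$ and $\lesssim$, depend only on the family unless stated otherwise. We write $[z,z']$ for the chordal distance, $\omega$ for normalized spherical area, and $\avg$ for an average.

\subsection{Reductions}\label{S:red}
By McMullen's theorem \cite{McM}, a family is unstable if and only if some multiplier is non-constant. In that case its bifurcation measure is non-zero \cite{DeM}. The following operations can only split the orbits of $G_p^0$, so we may apply them when proving Theorem \ref{T:mono}(a).

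First we specialize. Spread $(U,f)$ out over a variety defined over $\overline\Q$. Shrink this variety so that the curves form a topological fibration and every member is unstable, and take a $\overline\Q$-point. For large $p$ the specialized dynatomic polynomial is separable with roots of exact period $p$, because there are only finitely many parabolic cycles. A small loop in the special fiber deforms to a loop bounding a disc in a nearby generic fiber, and that fiber is conjugate to $(U,f)$ under an automorphism of $\C$.

Next we replace $f$ by an iterate. Call a critical point \emph{free} if it is not preperiodic over the function field. The local degrees of $f^n$ at its free critical points are bounded independently of $n$, since an infinite orbit visits each critical point of $f$ at most once.

Finally we shrink the base, pass to a finite cover, and conjugate. We may thus assume the following.
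\begin{enumerate}
\item The base $B$ is a smooth affine curve over a number field $\kk$. The map $f$ has a homogeneous lift $F$ over $\kk[B]$ whose resultant $\Res$ is a unit. We put $K=\kk(B)$.
\item The critical points are sections defined over $\kk$. Distinct critical points never meet, and neither do distinct critical values. The points $0,1,\infty$ are periodic.
\item The local degree $e_c$ at a free critical point $c$ is at most $E$, where $(2E)^3\le d$.
\end{enumerate}
We write $c_j=f^j(c)$, and we also use $f$ for the map $(t,z)\mapsto(t,f_t(z))$.

\subsection{Potentials}
See \cite{BR} for the following. Let $G_t=\lim d^{-n}\log\|F_t^n\|$, let $T=dd^cG$ be the Green current on $B\times\PP$, and let $\mu_t$ be the equilibrium measure of $f_t$. Tildes denote lifts to $\C^2$. The function
\[ g_t(z,z')=-\log|\tilde z\wedge\tilde z'|+G_t(\tilde z)+G_t(\tilde z')-\frac{\log|\Res(t)|}{d(d-1)} \]
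satisfies $\int g_t(z,\cdot)\,d\mu_t=0$ and $\sum_{f(y)=a}g_t(z,y)=g_t(f(z),a)$. A form $\sigma$ of degree $N$ has \emph{norm} $|\sigma(\tilde z)|e^{-NG_t(\tilde z)}$ at $z$. These definitions make sense at every place of $\kk$ and of $\C(B)$.

We always lift a point $x$ of period $p$ so that $F^p(\tilde x)=\tilde x$. This determines $\tilde x$ up to a root of unity, and gives $G(\tilde x)=0$ at every place.

For a critical point $c$ put $\nu_c=dd^cG_t(\tilde c(t))$. The bifurcation measure is $\nu_{\rm bif}=\sum_c(e_c-1)\nu_c$, and $h=\nu_{\rm bif}(B)>0$.

\subsection{Depth}
Fix a finite map $\pi:B\to\mathbb A^1$ over $\kk$, with set of branch values $\mathrm{Br}$. Discs, squares and derivatives on $B$ refer to the local coordinate $\pi$. The \emph{depth} of $t$ is
\[ s(t)=1+\log^+|\pi(t)|+\log^+\frac1{\operatorname{dist}(\pi(t),\mathrm{Br})}. \]
All squares and discs at depth $s$ will have size less than $e^{-s}/10$.

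At depth $s$ we have $|G-\log\|\cdot\||\le Cs$. The derivatives of $f$ and of the critical points are at most $e^{Cs}$, and distinct critical values are at least $e^{-Cs}$ apart. Summing the series that defines $G$ shows that $G-\log\|\cdot\|$ has modulus of continuity $Cs\,r^{c/s}$. Consequently, for discs of radius $r$,
\begin{equation}\label{E:holder}
\mu_t(D(z,r))\lesssim s\,r^{c/s},\qquad \nu_c(D(t,r))\lesssim s\,r^{c/s}.
\end{equation}

The potential of $\nu_c$ can be unbounded near a puncture \cite{DO}. The next lemma is where working over a number field first matters.

\begin{lemma}\label{L:tail}
We have $\nu_c\{s>\sigma\}\lesssim1/\sigma$ and $\deg c_j=d^j\nu_c(B)+O(1)$.
\end{lemma}

\begin{proof}
Near the ramification points of $\pi$ the potential is H\"older, so only the punctures matter. Take a local parameter $v$ at a puncture, defined over a number field, and multiply $F$ and $\tilde c$ by powers of $v$ to make them regular. The order of vanishing $n_j$ of $A_j=F^j(\tilde c)$ satisfies $n_{j+1}\le dn_j+\ord\Res$, so $n_j=O(d^j)$.

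By Eisenstein's theorem we may rescale $v$, $F$ and $\tilde c$ so that all Taylor coefficients are algebraic integers. Every conjugate of the series $A_j$ is bounded by $e^{Cd^j}$ on a fixed disc. Hence the leading coefficient of $A_j$ has norm at least $e^{-Cd^j}$.

It follows that the mean of $d^{-j}\log\|A_j/v^{n_j}\|$ on $|v|=e^{-\sigma}$ is a convex function of $\sigma$, bounded uniformly in $j$. Its slope is therefore $O(1/\sigma)$. Up to sign, this slope is the mass of $d^{-j}c_j^*\omega$ in $|v|<e^{-\sigma}$. These measures converge to $\nu_c$ on $B$, which gives the first claim and shows that $d^{-j}\deg c_j\to\nu_c(B)$. The second claim follows because $\deg c_{j+1}=d\deg c_j+O(1)$.
\end{proof}

\section{An upper bound for the ramification}\label{S:upper}

We identify a finite Galois-stable subset $X$ of $\PP(\overline{\C(B)})$ with a curve in $B\times\PP$. We write $X_t$ for its fibers, and $\ram(X)$ for the total ramification over $B$ of its normalization.

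\begin{proposition}\label{P:upper}
Let $Z$ be an orbit of $\mathrm{Gal}(\overline K/K)$ consisting of $D$ points of period $p$. Let $D_0$ be the common cardinality of the orbits of $G_p^0$ in $Z$. Then
\[ \ram(Z)\le D(h\log_dD_0+C). \]
Moreover, for $a\in\C$ outside a countable set, $Y_j=f^{-j}(a)$ satisfies $\ram(Y_j)\le d^j(hj+C)$.
\end{proposition}

\begin{proof}
Let $f^\#$ denote the spherical derivative. At a place $t\in B$ the chain rule gives
\[ \sum_{x\in Y_j}-\log (f^j)^\#(x)=\sum_c(e_c-1)\sum_{i=1}^jd^{j-i}\ord_t[c_i,a]. \]
By Lemma \ref{L:tail}, the sum over $t\in B$ is at most $d^j(hj+C)$. This bounds $\ram(Y_j)$. The points of $Y_j$ have bounded height, so the product formula gives
\begin{equation}\label{E:lyap}
\sum_{v\text{ puncture}}\ \avg_{x\in Y_j}\log(f^j)^\#_v(x)\le hj+C.
\end{equation}

Fix a puncture $v$ and work in the Berkovich line, with Gauss point $\zeta$ and path metric $\rho$. Put $\mu_j=d^{-j}(f^j)^*\delta_\zeta$, and let $\Gamma_j$ be the tree spanned by $\zeta$ and $f^{-j}(\zeta)$. The set $\bigcup_{i<j}f^{-i}(\Gamma_1)$ is connected, so it contains $\Gamma_j$. Hence $\Gamma_j$ has length $O(d^j)$.

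For $\xi\in\Gamma_j$ let $m(\xi)$ be the $\mu_j$-mass lying beyond $\xi$, as seen from $\zeta$. The residue characteristic is zero and $a$ is generic. So each $x\in Y_j$ lies in an open disc that $f^j$ maps bijectively onto the residue disc of $a$. If $\xi$ is its boundary point, then $\log(f^j)_v^\#(x)=\rho(\zeta,\xi)$, and these boundary points are distributed according to $\mu_j$. Thus the term of \eqref{E:lyap} at $v$ equals $\int_{\Gamma_j}m\,d\rho$.

Choose $j$ with $d^j\le D_0<d^{j+1}$, and let $X$ be any set of $D_0$ classical points. Write $1_x$ for the indicator of the segment from $\zeta$ to $x$, and put $n=\sum_{x\in X}1_x$. The Green function of $\mu_j$ differs from $g_v$ by $O(d^{-j})$, and is at least $\int_{\Gamma_j}(1_x-m)(1_y-m)\,d\rho$. Therefore
\begin{align*}
\sum_{x\ne y\in X}g_v(x,y)&\ge\int_{\Gamma_j}\bigl(n(n-1)-2(D_0-1)nm+D_0(D_0-1)m^2\bigr)d\rho-O(D_0)\\
&\ge-D_0\int_{\Gamma_j}m\,d\rho-O(D_0),
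\end{align*}
because the integrand is at least $-D_0m-1/4$ for every real $n$.

Now apply the product formula to the product of $\tilde x\wedge\tilde y$ over all pairs $x\neq y$ of $Z$ that lie in a common orbit of $G_p^0$. At $t\in B$, a cycle of length $e$ of the local monodromy stays in one orbit. It gives $e(e-1)$ pairs with $g_t\ge1/e$. So the places of $B$ contribute at least $\ram(Z)$, while the punctures contribute at least $-D(hj+C)$.
\end{proof}

\section{The distribution of Galois orbits}\label{S:dist}

For a place $v$ of $\kk$ put $s_v(t)=\log^+|\pi(t)|_v+\epsilon_v$. Here $\epsilon_v=1$ on a sufficiently large finite set of places, including the infinite ones, and $\epsilon_v=0$ elsewhere. A bihomogeneous form over $\kk[B]$ has \emph{size} $\Lambda$ if its norm on $\PP\times\PP$ is at most $e^{\Lambda s_v(t)}$ for all $v$ and $t$.

\begin{lemma}\label{L:det}
Let $\sigma_1,\dots,\sigma_M$ have the same bidegree and size $\Lambda\ge1+\log M$. Let $\mathcal O$ be a finite Galois-stable set of $M$-tuples of pairs of periodic points, on which $\Delta=\det(\sigma_i(\tilde x_j,\tilde y_j))$ does not vanish. For a suitable $C$, the function
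\[ \Theta(t)=C\Lambda s(t)-M^{-1}\avg_{\mathcal O}\log|\Delta(t)| \]
is at least $\Lambda s(t)$, and its mean on any square of side $r$ is $O(\Lambda\log(1/r))$.
\end{lemma}

\begin{proof}
At every place, $\log|\Delta|_v\le 2M\Lambda s_v$. Multiply suitable equal powers of the $\Delta$'s and take the norm down to $\Q(\pi)$. If there are $n$ factors in all, we obtain a non-zero polynomial $\Phi\in\Q[\pi]$ of degree $O(nM\Lambda)$, whose coefficients have a common denominator at most $e^{CnM\Lambda}$. Factoring $\Phi$ over $\C$ shows that the mean of $\log|\Phi|$ on the square is at least $-CnM\Lambda\log(1/r)$.

Now $\log|\Phi|$ is a sum of boundedly many terms, one for each sheet of $\pi$ and each embedding of $\kk$. Every term is at most $CnM\Lambda s$. So every term satisfies the same lower bound in the mean.
\end{proof}

Let $N=d^j$. The products $\prod_{i<j}P_i\circ F^i$, where the $P_i$ are monomials of degree $d-1$, have size $O(\log N)$. They are a basis of the forms of degree $N-1$ whenever $\Res\ne0$, because $f_*\mathcal O(-1)=\mathcal O(-1)^d$. Their determinant in the monomial basis is therefore a constant times a power of $\Res$. The case of $z^d$ shows that the constant is $\pm1$, and homogeneity gives the exponent. For periodic $x_1,\dots,x_N$ this yields
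\begin{equation}\label{E:vdm}
\log|\Delta|=-\sum_{i<i'}g_t(x_i,x_{i'})-\frac{Nj}{2d}\log|\Res|.
\end{equation}
Multiplying this basis by a coordinate function gives $N$ forms of degree $N$, which we call the \emph{standard forms}.

\subsection{One point}
Let $Z$ be a Galois orbit of $D$ periodic points, with $D$ large, and put $L=\log D$. A quantity is \emph{negligible}, written $\negl$, if it is $O(e^{-cL^2})$. Let $\lambda_t$ be the uniform probability measure on $Z_t$, and put $u_Z(t,z)=-\int g_t(z,\cdot)\,d\lambda_t$. Then $dd^cu_Z=[Z]/D-T$.

\begin{lemma}\label{L:one}
There is a function $e(t)\geq 0$ on $\{s\le L\}$ such that $e^2$ has mean $O(L^8/D)$ on every square of side at least $e^{-L^3}$, and such that
\[ \Bigl|\int\psi\,d(\lambda_t-\mu_t)\Bigr|\lesssim e(t)\|\nabla\psi\|_{L^2}+\negl,\qquad\int|u_Z(t,\cdot)|\,d\varrho\lesssim L^4e(t)+\negl. \]
Here $\psi$ is any $e^{L^7}$-Lipschitz function, and $\varrho\le e^{L^7}\omega$ is any probability measure.
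\end{lemma}

\begin{proof}
Apply Lemma \ref{L:det} and \eqref{E:vdm} to all $N$-tuples of distinct points of $Z$, where $D/d<N\le D$. The mean of $\avg_{x\ne y}g_t(x,y)$ on the square is then at most $CL^4/D$.

Obtain $\lambda'_t$ from $\lambda_t$ by spreading each atom over a disc of radius $e^{-L^8}$, and put $e(t)^2=\iint g_t\,d\lambda_t'\,d\lambda_t'$. This is the logarithmic energy of $\lambda'_t-\mu_t$. By the submean inequality and the modulus of continuity of $G$, it is at most $\avg_{x\ne y}g_t(x,y)+O(L^8/D)$. Replacing $\lambda_t$ by $\lambda_t'$ changes both left-hand sides negligibly. The two inequalities now follow from Cauchy--Schwarz for the energy. For the second one, note that a restriction of $\varrho$ has energy $O(L^7)$.
\end{proof}

\subsection{Two points}
The next lemma is conformally invariant, which makes it usable at large depth.

\begin{lemma}\label{L:small}
Let $\iota:\D\to\PP$ be holomorphic and non-constant. Let $N=d^j$, let $I\ge1$ be an integer, and let $0<\eps\le1/2$. There is a divisor on $\D$ of degree at most $(1+\eps)N\iota^*\mu_t(\D)+I$ with the following property. Every holomorphic section of $\iota^*\mathcal O(N)$ of norm at most $1$ that vanishes on this divisor has norm at most $e^{C_\eps s-c_\eps I}$ on $(1-\eps)\D$.
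\end{lemma}

\begin{proof}
For $a\in\PP$ let $P_a$ be a form of degree $N$ with norm $\exp(-g_t(f^j(z),a))\le e^{Cs}$. Choose $a$ at random according to $\mu_t$. The expected number of zeros of $\iota^*P_a$ is $N\iota^*\mu_t(\D)$, and the expectation of $|g_t(z,a)|$ is $O(s)$ for every $z$. So for some $a$ the number of zeros is at most $1+\eps$ times its expectation, and $|g_t(f^j\circ\iota,a)|$ has mean $O_\eps(s)$ on the circle of radius $1-\eps/3$.

Take these zeros together with $I$ times the origin. If $\sigma$ vanishes on this divisor, then $\sigma/P_a$ is holomorphic and is bounded by $e^{C_\eps s}$ on $(1-2\eps/3)\D$. Conclude by the Schwarz lemma.
\end{proof}

Let $W$ be the Galois orbit of a pair of periodic points, and now let $\lambda_t$ be the uniform measure on $W_t$. Suppose that forms $\sigma_1,\dots,\sigma_M$ of size $\Lambda$ are linearly independent on $W$. Apply Lemma \ref{L:det} to the Galois orbit of one tuple in $W^M$ with $\Delta\ne0$.

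Suppose further that, at a parameter $t$, the unit vectors in a subspace of codimension $n$ of $\C^M$ give combinations of norm at most $e^{C'\Lambda s-I}$ on a set $V\subset\PP\times\PP$. Then
\begin{equation}\label{E:nonconc}
\lambda_t(V)\le n/M+O_{C'}(\Theta(t)/I).
\end{equation}
Indeed, make a unitary change of basis adapted to the subspace. If a tuple has $n'$ points in $V$, then every term of $\Delta$ has at least $n'-n$ small factors. Hence $\log|\Delta|\le O(M\Lambda s)-(n'-n)I$. The average of $n'$ over the orbit is $M\lambda_t(V)$.

In what follows, a curve of \emph{bidegree $N$} in $\PP\times\PP$ is one whose two degrees are at most $N$.

\begin{corollary}\label{C:two}
Suppose that $W$ lies on no curve of bidegree $N=d^j$. For all univalent maps $\iota,\iota':\D\to\PP$,
\[ \lambda_t\bigl(\iota(\tfrac12\D)\times\iota'(\tfrac12\D)\bigr)\le4\mu_t(\iota\D)\,\mu_t(\iota'\D)+O\bigl(\Theta(t)/\sqrt N\bigr), \]
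where $\Theta$ is as in Lemma \ref{L:det}, with $\Lambda=O(\log N)$.
\end{corollary}

\begin{proof}
Use the products of standard forms in the two variables. Lemma \ref{L:small}, with $I=\lceil\sqrt N\rceil$, gives subspaces of codimensions $n_1$ and $n_2$ in the two factors. The tensors with one factor in these subspaces span a subspace of codimension $n_1n_2$. Apply \eqref{E:nonconc}.
\end{proof}

\section{Cycles with symmetries}\label{S:sym}

We now determine when two points of one cycle fail the hypothesis of Corollary \ref{C:two}. We use the following form of a theorem of Levin \cite{Levin}; see \cite[Corollary 2.4]{DFG}.

\begin{theorem}[Levin]\label{T:levin}
Let $\mu$ be the equilibrium measure of a complex rational map that is not a power, Chebyshev or Latt\`es map. Let $V$ be a disc meeting the Julia set, and let $A>1$. Only finitely many holomorphic maps $H:V\to\PP$ satisfy $H^*\mu=\alpha\mu$ with a constant $\alpha\in[1/A,A]$.
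\end{theorem}

\begin{lemma}\label{L:rigid}
There is $N_0$ with the following property. Let $x,y$ be periodic points such that $K(x)=K(y)$ has degree $D$ over $K$. Suppose that $(x,y)$ lies on a curve over $K$ of bidegree $N$, where $N_0\le N\le D^{1/100}$. Then $(f^a(x),f^b(y))$ lies on a curve over $K$ of bidegree $N_0$, for some $1\le a,b\le12\log_dN$.
\end{lemma}

\begin{proof}
Take a sequence of counterexamples with $N_0\to\infty$. Let $\Gamma$ be the $K$-irreducible curve through $(x,y)$, and let $\delta_1,\delta_2\in[1,N]$ be the degrees of its projections $\pi_1,\pi_2$. Define $a$ and $b$ by
\[ N^{10}\le d^a<dN^{10},\qquad\alpha:=d^{b-a}\delta_2/\delta_1\in[1,d). \]
On $\Gamma_t$ we compare three probability measures: the uniform measure $\lambda$ on the conjugates of $(x,y)$, and $m_i=\pi_i^*\mu_t/\delta_i$ for $i=1,2$.

Let $N_1$ be a power of $d$ comparable to $N^{60}$. Multiply the standard forms of degree $N_1$ in the first variable by the monomials of degree $\delta_1-1$ in the second. This gives $N_1\delta_1$ forms of size $O(N)$. They are independent on $\Gamma$, and hence on the Galois orbit, by B\'ezout's theorem. Do the same with the variables exchanged.

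Fix a closed square of parameters containing no power, Chebyshev or Latt\`es map. By Markov's inequality we can choose a generic $t$ in it at which four functions are bounded by a constant times the estimates for their means. These are the two functions $\Theta$ just defined, the function $e^2$ of Lemma \ref{L:one} for $x$, and the function $\Theta$ of Corollary \ref{C:two} for $(f^a(x),f^b(y))$, in a bidegree comparable to $N_0$. Pass to a subsequence with $t\to t_*$ and $\alpha\to\alpha_*$, and write $\mu_*=\mu_{t_*}$.

\emph{Step 1: the three measures agree.} A \emph{piece} over a disc $V$ is a set $\iota(V)$, where $\iota:2V\to\Gamma_t$ is a holomorphic section of $f_t^a\circ\pi_1$ that avoids the singular points, and on which both coordinates omit $0,1,\infty$. Suppose that $\overline{2V}$ contains no critical value of $f^j_{t_*}$. Then all but a fraction $O(d^{-j})$ of the $d^a$ inverse branches of $f_t^a$ exist on $2V$, by the usual count \cite{Lyu}. All but $O(N^2)$ of these lift to $\delta_1$ pieces.

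Given $\eps>0$, we can therefore choose finitely many disjoint discs $V$ of diameter less than $\eps$, with slightly smaller concentric discs $V^-$, such that the sets $\iota(V^-)$ carry $m_1$-mass $1-O(\eps)$. By Lemma \ref{L:one} they also carry $\lambda$-mass $1-O(\eps)$, since the relevant cutoff function has $\|\nabla\psi\|_{L^2}=O_\eps(N^5)$.

On a piece, Schottky's theorem trivializes the factor $\mathcal O(\delta_1-1)$ with distortion $e^{O(N)}$, and likewise $\mathcal O(\delta_2-1)$. So Lemma \ref{L:small} and \eqref{E:nonconc}, with $I=N^{30}$, give
\[ \lambda(\iota V^-)\le(1+\eps)\,m_i(\iota V)+O_\eps(N^{-29})\qquad(i=1,2). \]
There are $O_\eps(N^{11})$ pieces. Hence the sum over the pieces of the smallest of the three masses is $1-O(\eps)$.

\emph{Step 2: local symmetries.} Fix a disc $V_0$, centered on the Julia set of $f_{t_*}$, over which there are at least $d^a\delta_1/2$ pieces. Let $\eps\to0$ in Step 1. For all but a fraction $o(1)$ of the pieces over $V_0$, both $d^a\delta_1\iota^*\lambda$ and $d^a\delta_1\iota^*m_2$ are then weakly close to $d^a\delta_1\iota^*m_1=\mu_t$. For these pieces the maps $H=f_t^b\circ\pi_2\circ\iota$ satisfy $H^*\mu_t\to\alpha_*\mu_*$ on $V_0$.

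These maps form a normal family, since otherwise Zalcman's lemma would produce an atom of $\mu_*$. Every limit satisfies $H^*\mu_*=\alpha_*\mu_*$. By Theorem \ref{T:levin}, any limit of $(f^a\times f^b)_*\lambda$ gives positive mass to a finite union of graphs.

On the other hand, Corollary \ref{C:two} bounds the mass of $\frac12V\times\frac12V'$ under such a limit by $4\mu_*(\overline V)\mu_*(\overline{V'})$. As $\mu_*$ has no atoms, covering a graph by small products of this kind shows that it has mass zero. This is a contradiction.
\end{proof}

Let $\cC$ be the union of the cycles of the $(f\times f)$-periodic irreducible curves over $\overline K$ of bidegree $N_0$ that dominate both factors. This union is finite. Indeed, embed $\overline K$ in $\C$. On a periodic curve the measures $m_1$ and $m_2$ coincide, since both are the equilibrium measure of the return map. Given infinitely many such curves, a subsequence would be unbranched over one disc meeting the Julia set. Their branches would contradict Theorem \ref{T:levin}.

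\begin{definition}
Fix $C_0$ such that $\cC$ does not contain the graph of $f^j$ for any $j>C_0$. For a point $x$ of period $p>C_0$, put
\[ S=\{j\in\Z/p:(x,f^j(x))\in\cC\}. \]
The \emph{reduced period} $p_*$ of $x$ is the least integer $j>C_0$ whose class lies in $S$.
\end{definition}

The set $S$ is unchanged by $f$ and by the Galois action. It contains $0$ and has bounded cardinality. By B\'ezout's theorem,
\begin{equation}\label{E:count}
\text{at most $Cd^{p_*}$ periodic points have a given reduced period $p_*$.}
\end{equation}
In particular $p_*\to\infty$ as $p\to\infty$. The degree $D=[K(x):K]$ also tends to infinity, by the Northcott property for finitely generated fields \cite{Mor}.

\begin{proposition}\label{P:sym}
For $p$ large, the following hold.
\begin{enumerate}
\item[(a)] If $(f^i(x),f^{i+j}(x))$ lies on a curve over $K$ of bidegree $N$, where $N_0\le N\le D^{1/100}$, then $j$ is within $C\log N$ of $S$.
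\item[(b)] The set $S$ is covered by $q$ arcs of bounded length, where $q\le C$ and $q\le p/(p_*-C)$.
\item[(c)] We have $ip_*=jp+O(1)$ for some integers $1\le j\le i\le C$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Apply Lemma \ref{L:rigid} repeatedly. We get a sequence of pairs of points of the cycle. By B\'ezout's theorem, each pair lies on a unique $K$-irreducible curve of bidegree $N_0$, and each curve is the image of the previous one. The map $f^a\times f^b$ multiplies the ratio of the two degrees by $d^{a-b}$. So after the first step, the accumulated value of $a-b$ changes only by a bounded amount. Some pair therefore recurs with the same accumulated value. Its curve is periodic, so it lies in $\cC$.

(b) If $j,j'\in S$, then $(f^j(x),f^{j'}(x))$ lies on the composition of $\cC$ with its transpose. By (a), $j'-j$ is within $O(1)$ of $S$. So the cyclic distance between $j$ and $j'$ is either $O(1)$ or at least $p_*-O(1)$.

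(c) Composing $\cC$ with itself shows in the same way that $ip_*$ is within $O(1)$ of $S$ for $0\le i\le\#S$. Two of these multiples are near the same element of $S$.
\end{proof}

\section{A reference curve}\label{S:ref}

Fix a Galois orbit $Z$ of $D$ points of large period $p$, and put $L=\log D$. Choose a small constant $\kappa>0$, and then a constant $\eps>0$ much smaller than $\kappa$. Put
\[ \eta=D^{-\kappa},\qquad\theta=\eta^{1/100},\qquad\beta=L^{-5},\qquad\ell=\lfloor L^{10}\rfloor,\qquad k=\lceil124\log_dL\rceil. \]
We work in $\Omega=\{s\le\eps L\}$. By Lemma \ref{L:tail}, its complement has bifurcation mass $O(1/L)$.

\subsection{Squares}
Let $\nu=\nu_{\rm bif}+\pi^*\omega$. Let $r_1(t)$ and $r_2(t)$ be the radii of the largest open discs about $t$ of $\nu$-mass at most $\eta$ and $\eta^{1.1}$, respectively. Near $\Omega$ these functions are $1$-Lipschitz. By \eqref{E:holder} they lie between $e^{-CL^2}$ and $\eta^{1/3}$.

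Fix a dyadic grid. The \emph{large squares} $P$ and the \emph{small squares} $Q$ are the maximal dyadic squares meeting $\Omega$ whose side is at most the value at the center of $\theta r_1$, respectively $\theta^3r_2$. We write $r$ for the side of $Q$.

In each family, the dilates by a factor $M\le L^{100}$ have overlap $O(M^2)$. There are $O(L^2)$ possible side lengths. Comparing masses for each side length shows that there are at most $\eta^{-1.03}$ large squares and at most $\eta^{-1.2}$ small squares. After a random translation of the grid, we may also assume that
\begin{equation}\label{E:layer}
\nu\Bigl(\bigcup_Q\{\operatorname{dist}(t,\partial Q)\le5\beta r\}\Bigr)\lesssim L^2\beta=L^{-3}.
\end{equation}

\subsection{Preimages of a generic point}
Let $\cS$ consist of $0,1,\infty$ and the sections $c_j$, for all critical points $c$ and $1\le j\le k$. For $a\in\C$ and $\ell-L\le j\le\ell$ put
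\[ Y_j=f^{-j}(a),\qquad u_j(t,z)=-d^{-j}g_t(f_t^j(z),a). \]
Then $dd^cu_j=[Y_j]/d^j-T$, up to the pullback of a measure on $B$ of mass $O(d^{-j})$.

For random $a$, the expectation of $|u_j|$ is $O(sd^{-j})$ at every point. So we can fix $a$ such that, over $\{s\le L\}$, each $u_j$ has $L^1$ norm at most $d^{-\ell/2}$. We require this on $B\times\PP$, along each section in $\cS$, and along each critical point. We also take $a$ generic. Then the $Y_j$ are smooth, they meet all critical and postcritical sections transversally, and Proposition \ref{P:upper} applies.

We record two consequences. First, the measures $d^{-j}\sum_{c_j(\tau)=a}\delta_\tau$ agree with $\nu_c$ up to negligible error at scale $e^{-L^3}$. We will therefore estimate the number of solutions of $c_j=a$ in a set by the $\nu_c$-mass of a slightly larger set. The total masses also agree, so this applies to the tails $\{s>\sigma\}$ with $\sigma\le\eps L$ as well.

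Second, put $Y=Y_{\ell-k}$. By \eqref{E:holder}, for every $b\in\cS$ the function
\begin{equation}\label{E:trunc}
\avg_{y\in Y_t}\log^+\bigl(e^{-L^3}/[y,b(t)]\bigr)
\end{equation}
has negligible mean on every square of side at least $e^{-L^3}$.

\begin{lemma}\label{L:jensen}
Let $\Delta$ be a large or small square, and suppose that $Y$ omits $\infty$ over $3\Delta$. Let $X$ be a union of components of $Y$ over $3\Delta$ that contains a fraction $m$ of the sheets. Then the spherical area of $X$ over $2\Delta$ is $O((L^3m+\negl)\deg Y)$. The same bound holds for the number of intersections over $\Delta$ of $X$ with any $b\in\cS$ that omits $0,1,\infty$ on $3\Delta$.
\end{lemma}

\begin{proof}
By \eqref{E:trunc}, the function $\sum_{y\in X_t}\log[y,b]$ has mean absolute value $O((L^3m+\negl)\deg Y)$ on $3\Delta$. Its Laplacian is the intersection divisor minus $\sum_y(y^*\omega+b^*\omega)$. Integrate against a cutoff function, first for $b=\infty$ and then for general $b$. The area of $b$ is bounded by Montel's theorem.
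\end{proof}

\subsection{Good crossings}
A \emph{leaf} over a large square $P$ is a component of $Y$ of degree one over the dilate $LP$. Let $m_P$ be the fraction of sheets that are not leaves. There are at most twice as many such sheets as ramification points, so $\sum_Pm_P\lesssim L^2\ell$ by Proposition \ref{P:upper}.

A \emph{crossing} is a pair $(c,\tau)$, where $c$ is a free critical point and $c_\ell(\tau)=a$. If $\tau\in\Omega$, let $Q\subset P$ be the squares containing $\tau$, and put
\[ R=\theta^2r_2(\tau),\qquad n=\lfloor3\log_d(\eps L/s(\tau))\rfloor. \]

\begin{definition}
A crossing with $\tau\in\Omega$ is \emph{good} if the following hold.
\begin{enumerate}
\item[(G1)] Over $LP$, the $Y_j$ meet no preperiodic section in $\cS$, and the non-constant sections in $\cS$ omit $0,1,\infty$. Moreover $m_P\le\eta^{0.9}$.
\item[(G2)] The point $(\tau,c_k(\tau))$ lies on a leaf $y$, and $\sup_P[y,b]\ge e^{-2L^3}$ for all $b\in\cS$.
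\item[(G3)] The leaf $y$ meets each $b\in\cS$ at most once over $D(\tau,3R)$.
\item[(G4)] Over $D(\tau,R)$, it meets no section $c'_j$ with $1\le j\le k-n$.
\item[(G5)] It meets no $b\in\cS$ within distance $4\beta r$ of $\partial Q$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{L:good}
All but $O(d^\ell/L)$ crossings are good.
\end{lemma}

\begin{proof}
We treat the conditions in order, each time assuming the previous ones.

(G1) The forbidden intersections occur at $O(d^k)$ parameters, and at most $CL^2\ell\eta^{-0.9}$ squares have $m_P>\eta^{0.9}$. Each large square has mass at most $\eta$.

(G2) By Lemma \ref{L:jensen}, the sheets that are not leaves carry $O(d^{\ell-k}L^{15})$ crossings. By \eqref{E:trunc}, the leaves violating the second condition are a negligible fraction, and Lemma \ref{L:jensen} applies to them too.

(G3) By S{\l}odkowski's theorem \cite{Slo}, the leaves together with $0,1,\infty$ extend to a holomorphic motion $H_t$ of $\PP$ over the disc inscribed in $LP$. On the concentric disc of half the radius, $\gamma(t)=H_t^{-1}(b(t))$ is constant or $3$-quasiregular, and it omits $0,1,\infty$. Write $\gamma=\hat\gamma\circ\chi$, where $\chi$ is a $3$-quasiconformal map onto $\D$ sending the center to $0$, and $\hat\gamma$ is holomorphic. After replacing $\hat\gamma$ by $1/\hat\gamma$ if necessary, it is uniformly bounded on $\frac12\D$.

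We may assume that some leaf satisfying (G2) meets $b$ over $2P$. The maps $H_t$ are uniformly H\"older, so the oscillation of $\gamma$ on $2P$ is at least $e^{-CL^3}$. By Jensen's formula, $\hat\gamma'$ has $O(L^3)$ zeros $z_i$ in $\frac14\D$, and
\[ \hat\gamma''/\hat\gamma'=\sum_i(z-z_i)^{-1}+O(L^3)\quad\text{on }\tfrac18\D. \]
As $\chi$ is quasisymmetric, it follows that $\gamma$ is injective on $D(\tau,3R)$, unless some point $\chi^{-1}(z_i)$ lies in $D(\tau,\theta^{-1/2}R)$. Each such point excludes a set of $\tau$ of mass at most $\eta^{1.1}$. The total excluded mass is $O(\eta^{0.07}L^4)$. Injectivity of $\gamma$ gives (G3).

(G4) Suppose that $y$ meets $c'_{k-i}$ at $t'\in D(\tau,R)$, with $i\ge n$. Then $c'_{\ell-i}(t')=a$ and $s(t')\gtrsim Ld^{-i/3}$. By (G3), the data $(c,c',i,t')$ determine $\tau$. By Lemma \ref{L:tail}, the number of such crossings is
\[ \lesssim\sum_{i\ge0}d^{\ell-i}d^{i/3}/L\lesssim d^\ell/L. \]

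(G5) Argue as for (G4), using \eqref{E:layer}.
\end{proof}

Near a puncture, different critical orbits can be so close that several crossings lie on one component. The next lemma shows that this creates no genus.

\begin{lemma}\label{L:disc}
Let $(c,\tau)$ be good, and let $X_\tau$ be the component of $Y_\ell$ over $Q$ through $(\tau,c(\tau))$. Then $X_\tau$ is a disc of degree at most $L$ over $Q$, and $f:X_\tau\to f(X_\tau)$ has degree $e_c$. Distinct good crossings give distinct components.
\end{lemma}

\begin{proof}
Let $X_i(\rho)$ be the component of $Y_{\ell-i}$ over $D(\tau,\rho)$ through $(\tau,c_i(\tau))$. The map $f:X_{i-1}(\rho)\to X_i(\rho)$ branches only where $X_i(\rho)$ meets a critical value $c_1'$. At such a parameter, $y$ meets $c'_{k-i+1}$. So (G4) shows that $n\ge1$ and that $X_n(R)$ has degree one.

Put $R_i=\theta^{(n-i)/2n}R$. We show by descending induction that $X_i(R_i)$ is a disc of degree at most $E^{n-i}$. If this holds for $i$, then the projection of $X_i(R_i)$ is a Blaschke product. So $X_i(R_{i-1})$ is a disc, and by Cartan's lemma its hyperbolic diameter in $X_i(R_i)$ is $O(\theta^{1/(2nE^n)})$. Since $nE^n\le(2E)^n\le\eps L/s$, this diameter is $O(e^{-\kappa s/200\eps})$. The same bound holds for the spherical diameter, because $Y_{\ell-i}$ omits $0,1,\infty$.

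For $\eps$ small, this is less than the distance between distinct critical values. So $X_i(R_{i-1})$ meets at most one critical value, and by (G3) it does so at most once. A connected cover of a disc branched over at most one point is a disc, and here its degree is at most $E$. This completes the induction.

Finally, $Q\subset D(\tau,R_0)$ and $E^n\le L$. Under a proper holomorphic map between discs, the preimage of a square is a union of discs. The last cover is totally ramified at $(\tau,c(\tau))$, which is the only critical point of $f$ on $X_\tau$.
\end{proof}

\section{A lower bound for the ramification}\label{S:lower}

Let $X$ be a curve, $Q$ a small square, $t\in Q$ generic and $x\in X_t$. Let $\deg_Q(x)$ be the degree of the component over $Q$ of the normalization of $X$ that contains $x$. By Riemann--Hurwitz,
\begin{equation}\label{E:RH}
\text{the ramification of $X$ over $Q$ is at least }\sum_{x\in X_t}\Bigl(1-\frac1{\deg_Q(x)}\Bigr).
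\end{equation}
We will bound the summand from below by a test function that can be integrated by equidistribution.

\subsection{Tubes}
Let $A_Q$ be the set of points of $Q$ whose distance from $\partial Q$ is between $\beta r$ and $2\beta r$. Let $A_Q^+$ be the $3\beta r$-neighborhood of $\partial Q$, and let $t_0$ be a corner of $Q$.

Fix a free critical point $c$ that has a good crossing in $Q$, and rotate the sphere so that $c_k(t_0)=0$. By Montel's theorem, the leaves and the sections in $\cS$ have diameter $O(1/L)$ over $10P$. We may therefore ignore the sections that leave the unit disc. For the leaf $y$ of a good crossing $(c,\tau)$ in $Q$, put
\[ \delta=\beta^2\min_{b\in\cS}|y(t_0)-b(t_0)|,\qquad w=(z-y(t))/\delta. \]

By (G2) and Jensen's formula, $y-b$ has $O(L^3)$ zeros in $5P$. By (G3), at most one of them lies in $D(\tau,3R)$. So on $2Q$ the function $y-b$ is comparable to a constant or to a linear function. Using (G5), we get
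\begin{equation}\label{E:delta}
\delta\ge e^{-L^6},\qquad|y-b|\gtrsim\delta/\beta\quad\text{on }A_Q^+.
\end{equation}
The \emph{tube} of $y$ is the set $\{t\in A_Q^+,\ |w|<100\}$. By \eqref{E:delta}, $f^k$ is an unbranched covering over it.

Let $y'$ be another sheet of $Y$ that is a graph over $L^{30}Q$ and enters the tube. It is disjoint from $y$, so Harnack's inequality for $\log|y-y'|$ gives
\begin{equation}\label{E:slow}
|dw/dt|\lesssim L^{-24}/r\quad\text{along $y'$ over }2Q.
\end{equation}
By Rouch\'e's theorem and \eqref{E:delta}, $y'$ also meets $c_k$ over $Q$.

Select a maximal family of the leaves $y$ for which the discs $D(y(t_0),\delta/10)$ are disjoint. It has $O(\beta^{-4}L^6k)=O(L^{27})$ members. By \eqref{E:slow}, the leaf of every good crossing $(c,\tau)$ in $Q$ lies in the part $|w|<1/2$ of a selected tube.

Each component of the preimage of a selected tube under $f^k$ is a cyclic cover of some degree $e$. Call it \emph{twisted} if $2\le e\le L$. An intersection of $y$ with $c_j'$ moves $O(d^{k-j})$ of the $d^k$ branches. So by (G3) and (G4), the twisted components over one tube have total degree $O(d^n)=O(L^3)$.

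Fix a smooth cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $\frac12\D$ and supported in $\D$. On a twisted component of degree $e$, consider the function $(1-1/e)\,\chi(w\circ f^k)$, extended by zero. Let $\varphi=\varphi_Q$ be the maximum of these functions over all free $c$, all selected tubes and all twisted components.

For a curve $X$, and for functions $\Psi_Q$ on $X$ over the rings $A_Q$, write
\[ \langle\Psi\rangle_X=\sum_Q\ \avg_{t\in A_Q}\ \avg_{x\in X_t}\Psi_Q(t,x). \]

\begin{lemma}\label{L:conf}
Let $X$ be one of the curves $f^i(Z)$ or $Y_j$. Then $\langle\mathbf 1\{\varphi>1-1/\deg_Q\}\rangle_X\lesssim L^{-11}$.
\end{lemma}

\begin{proof}
We first show that $w\circ f^k$ sweeps out little area along $X$. On a selected tube put $\Xi=\chi_1(t)\chi_2(w)\,i\,dw\wedge d\bar w$. Here $\chi_1=1$ on $A_Q$ and is supported in $A_Q^+$, while $\chi_2=1$ on $|w|\le2$ and is supported in $|w|<3$. Let $\Xi'$ be the pullback of $\Xi$ to the twisted components.

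Let $n_Q\deg Y$ be the number of intersections of $Y$ with $c_k$ over $Q$. Let $m_Q$ be the fraction of sheets of $Y$ that are not graphs over $L^{30}Q$. Then $\sum n_Q\lesssim d^k$ and $\sum m_Q\lesssim L^{60}\ell$. We claim that
\[ \int T\wedge\Xi=\frac1{\deg Y}\int_Y\Xi+\negl\lesssim L^{-48}n_Q+L^6m_Q+\negl. \]
The bound for the graphs is \eqref{E:slow}. For the other sheets, $w^*\omega-z^*\omega$ is $dd^c$ of a function bounded by $O(L^6)$, and Lemma \ref{L:jensen} controls $z^*\omega$.

Since $(f^k)^*T=d^kT$, summing over all $Q$ and all selected tubes gives
\[ \sum\int T\wedge\Xi'\lesssim L^{27}\cdot L^3d^{-k}\,(L^{-48}d^k+L^{76})\lesssim L^{-18}. \]
The same bound holds with $[X]/\deg X$ in place of $T$. For $Y_j$ the difference is negligible. For $f^i(Z)$ it is $\sum\int u_{f^i(Z)}\,dd^c\Xi'$, which is $O(\eta^{-1.2}L^CD^{-1/2})$ by Lemma \ref{L:one}.

Now suppose that $\varphi(t,x)>1-1/\deg_Q(x)$. Then $x$ lies in a twisted component of degree $e>\deg_Q(x)$, and $|w\circ f^k|<1$ at $x$. Follow $x$ along the boundary of the square through $t$ concentric with $Q$. It returns after fewer than $e$ turns, which is impossible inside the twisted component. So within $L$ turns, $|w\circ f^k|$ increases from $1$ to $2$.

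By Cauchy--Schwarz, the integral of $|d(w\circ f^k)/dt|^2$ along this path is $\gtrsim1/(Lr)$. Each lift of the contour is used by at most $L$ points $x$. Averaging over the contours bounds the quantity in the lemma by $O(L^2\beta^{-1}L^{-18})=O(L^{-11})$.
\end{proof}

\subsection{The contribution of one point of the cycle}
Put $m=\lfloor\frac1{10}\log_dD\rfloor$. To avoid counting the same ramification at nearby points of a cycle, we use
\[ \psi=\Bigl(\varphi-\max_{1\le j\le m}\varphi\circ f^j\Bigr)^+. \]

\begin{lemma}\label{L:site}
For every $i$ we have $\langle\psi\rangle_{f^i(Z)}\ge h-O(1/L)$.
\end{lemma}

\begin{proof}
We first treat $Y_\ell$. Let $(c,\tau)$ be a good crossing in $Q$, and let $e$ be the degree of $X_\tau$. By Lemma \ref{L:disc} and (G5), $X_\tau$ is a connected unbranched cover over the ring $A_Q$. So over $A_Q$ it lies in a twisted component of degree $e$, and $\varphi\ge1-1/e$ on it.

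The forward images of $X_\tau$ have degree at most $e/e_c$. Outside the exceptional sets of Lemma \ref{L:conf} for the curves $Y_{\ell-j}$, we therefore have $\varphi\circ f^j\le1-e_c/e$ on $X_\tau$, and so $\psi\ge(e_c-1)/e$. Thus $X_\tau$ contributes $e_c-1$ to the sum of $\psi$ over a fiber. By Lemmas \ref{L:tail} and \ref{L:good},
\[ \langle\psi\rangle_{Y_\ell}\ge d^{-\ell}\sum_{(c,\tau)\text{ good}}(e_c-1)-O(mL^{-11})\ge h-O(1/L). \]

On each fiber, $\psi$ is $e^{L^7}$-Lipschitz, and $\|\nabla\psi\|_{L^2}^2\le L^Cd^m$ by conformal invariance. Replacing $Y_\ell$ by the measures $\mu_t$ costs a negligible amount, as one sees by mollifying $\psi$. By Lemma \ref{L:one}, replacing the $\mu_t$ by $f^i(Z)$ costs $O(\eta^{-1.2}L^CD^{1/20-1/2})$.
\end{proof}

\subsection{Summing over the cycle}

\begin{proposition}\label{P:lower}
Let $p_*$ be the reduced period of the points of $Z$. Then $\ram(Z)\ge D(hp_*-C)$.
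\end{proposition}

\begin{proof}
Put $J=\min(p,\lfloor L^2\rfloor)$. For $x\in Z_t$ write $x_i=f_t^i(x)$. The map $f^i$ is birational on $Z$, so $\deg_Q(x_i)=\deg_Q(x)$. Call $x$ \emph{exceptional} if one of the following holds for some $i,i'\in[0,J)$:
\begin{enumerate}
\item $\varphi(x_i)>1-1/\deg_Q(x)$;
\item $\varphi(x_i)\varphi(x_{i'})>0$, although $i'-i$ is at distance more than $m/4$ from $S$.
\end{enumerate}
We claim that $\langle\mathbf 1\{\text{exceptional}\}\rangle_Z\lesssim L^{-9}$. For (1), this is Lemma \ref{L:conf}.

For (2), let $N$ be a power of $d$ comparable to $\eta^{-5}$. As $\kappa$ is small, Proposition \ref{P:sym}(a) shows that Corollary \ref{C:two} applies to $(x_i,x_{i'})$. The support of $\varphi$ in a fiber is covered by $O(L^{30})$ sets $\iota(\frac12\D)$, where $\iota$ is an inverse branch of $f_t^k$ on a disc $\{|w|<2\}$.

The leaves that enter a tube meet $c_k$ over $Q$, so they make up a fraction $O(d^k\eta)$ of the sheets of $Y$. The other sheets make up a fraction at most $\eta^{0.9}$. Since $u_{\ell-k}$ is small in $L^1$, it follows that $\mu_t(\iota\D)\lesssim\eta^{0.9}$ for all but a negligible proportion of $t\in A_Q$. The total contribution of (2) is therefore at most $\eta^{-1.2}L^C(\eta^{1.8}+\eta^{2.5})$. This proves the claim.

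Let $x$ be non-exceptional. By Proposition \ref{P:sym}(b), the indices $i<J$ with $\varphi(x_i)>0$ lie in $q$ arcs of $\Z/p$ of length at most $m$. On each arc, the sum of the $\psi(x_i)$ telescopes to at most the largest $\varphi(x_i)$. Hence
\[ \sum_{i<J}\psi(x_i)\le q\Bigl(1-\frac1{\deg_Q(x)}\Bigr). \]
Average over $x$ and $t$, and sum over $Q$. By \eqref{E:RH} and Lemma \ref{L:site},
\[ \frac{\ram(Z)}D\ge\frac Jq\Bigl(h-\frac CL\Bigr)-O(L^{-7}). \]
By Proposition \ref{P:upper} the left-hand side is $O(L)$, and $q$ is bounded. So $J=O(L)$, which forces $J=p$. The proposition follows because $p/q\ge p_*-C$.
\end{proof}

\section{Components, monodromy and genus}

\begin{proof}[Proof of Theorems \ref{T:main} and \ref{T:mono}(a)]
We may assume that $p$ is large, and we make the reductions of Section \ref{S:red}. Consider an orbit of $G_p^0$ of cardinality $D_0$ and reduced period $p_*$, contained in a Galois orbit $Z$ of cardinality $D$. Propositions \ref{P:upper} and \ref{P:lower}, together with \eqref{E:count}, give
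\begin{equation}\label{E:final}
hp_*-C\le\frac{\ram(Z)}D\le h\log_dD_0+C,\qquad D_0\le D\le Cd^{p_*}.
\end{equation}
Since $h>0$, the cardinality $D_0$ is comparable to $d^{p_*}$. By \eqref{E:count}, there are boundedly many orbits for each value of $p_*$. By Proposition \ref{P:sym}(c), $p_*=\alpha p+O(1)$ with $\alpha$ in a finite set of positive rationals. So $p_*$ takes boundedly many values for each $p$.

Every component of $\Dyn_p(\F)$ is a union of orbits of $G^0_p$, and $\Dyn_p(\F)$ maps onto $\Cyc_p(\F)$. This gives Theorem \ref{T:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:mono}(b)]
We return to the original family. A cycle moved by a small loop around $t\in U$ converges to a parabolic cycle of $f_t$. A parabolic cycle with $j$ cycles of petals absorbs at most $j+1$ cycles of period $p$, and there are at most $2d-2$ cycles of petals in all. Hence each generator of $G_p^0$ moves at most $4d-4$ cycles.

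On an orbit with more than one element, take a system of maximal proper blocks. The action on the blocks is primitive. Some generator moves a block, so the blocks have at most $4d-4$ elements, and this generator moves at most $4d-4$ blocks. By a theorem of Jordan \cite[Section 3.3]{DM}, a primitive group containing a non-trivial element of bounded support contains the alternating group, unless its degree is bounded. In the latter case we take the whole orbit as one block.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:genus}]
No specialization is needed here. After the other reductions, the geometric components of $Z$ are conjugate to one another, and their degree lies between $D_0$ and $D$. So the formula follows from \eqref{E:final} and Riemann--Hurwitz.

It remains to undo the reductions. Passing to an iterate multiplies $h$ and $\log d$ by the same factor. Removing finitely many parameters changes the ramification by at most a constant times the degree. An unramified base change of degree $j$ multiplies $h$ and the total ramification by $j$, and it splits each component into at most $j$ components of comparable degree.
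\end{proof}

The examples in the introduction show two ways for $\Cyc_p(\F)$ to be disconnected for infinitely many $p$. We do not know whether there are others.

\begin{question}
Let $\F$ be unstable. Suppose that the only non-constant rational maps commuting with an iterate of $f$ are the iterates of $f$. Suppose also that $f$ is not the quotient of a rational map by a non-trivial finite group of M\"obius transformations. Is $\Cyc_p(\F)$ connected for all large $p$?
\end{question}

\end{document}
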